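\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dummy}{dummy}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[dummy]{Remark}
\newtheorem{question}[dummy]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\mathbb{G}_m}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\epsilon}
\newcommand{\Hom}{\mathit{Hom}}
\newcommand{\Dil}{\mathrm{Dil}}

\begin{document}

\title[Fillable augmentations]{Fillable augmentations of positive braid closures and twist knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, over every field, which augmentations are induced by orientable exact Lagrangian fillings for all Legendrian positive braid closures, for the twist knots studied by Gao and Rutherford, and for a maximal Thurston--Bennequin representative of every positive alternating knot. To do so, we strengthen the algebraic torus obstruction of Gao and Rutherford to a first order condition on the invertible functions of the augmentation variety, and prove that for these Legendrians the condition is also sufficient. In particular, every augmentation of a positive braid knot is fillable. We also prove the conjecture of Shende and Speyer that describes the union of the cluster tori in an open positroid variety.
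\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda\subset\R^3$ be an oriented Legendrian link and $\F$ a field. An exact Lagrangian filling $L$ of $\Lambda$, equipped with a rank $1$ local system over $\F$, determines an augmentation $\e:\A(\Lambda)\to\F$ of the Legendrian contact DGA, well defined up to DGA homotopy \cite{EHK,K}. Our fillings are always embedded and oriented compatibly with $\Lambda$, and accordingly our augmentations are always $2$-graded. Call an augmentation {\bf fillable} if, up to DGA homotopy, it arises in this way. Gao and Rutherford \cite[Question 1.1]{GR} ask the following.

\begin{question}\label{q:main}
For given $\Lambda$ and $\F$, which augmentations are fillable?
\end{question}

For a knot, several necessary conditions are known.
\begin{enumerate}
\item The genus of $L$ is determined by $\mathit{tb}(\Lambda)$; see \cite{Chan}.
\item The linearized homology of $\e$ is determined by the homology of $L$; see \cite{Ekh,DR}.
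\item So is the $A_\infty$ structure on linearized cohomology; see \cite{EL,Etgu}.
\item The local systems on $L$ give an injective map from an algebraic torus of dimension $b_1(L)$ to the augmentation variety; see \cite[Proposition 1.2]{GR}.
\end{enumerate}
Gao and Rutherford use (4) to find a non-fillable augmentation of each maximal $\mathit{tb}$ negative twist knot with odd crossing number $\geq5$. In this article, we strengthen (4) for all knots. We then prove that the stronger condition is the only obstruction for a large class of Legendrians containing these twist knots.

The twist knots illustrate the condition. Their augmentation variety is $\{(a,b)\mid 1+ab\neq0\}$, and the non-fillable augmentation of \cite{GR} is the origin, which is the critical point of the invertible function $1+ab$. In general, let $X(\Lambda)$ be the augmentation variety over the algebraic closure $\K$ of $\F$. A {\bf logarithmic form} is a $1$-form $\sum_i c_i\,d\log u_i$ with $c_i\in\K$ and with the $u_i$ invertible functions on $X(\Lambda)$. A point $\e$ is {\bf non-critical} if $X(\Lambda)$ is smooth at $\e$ and every logarithmic form that vanishes at $\e$ vanishes identically near $\e$.

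\begin{theorem}\label{thm:obs}
Let $L$ be a filling of a Legendrian knot $\Lambda$. The augmentations that are DGA homotopic to one induced by $L$ form a Zariski open subset of $X(\Lambda)$, and all of them are non-critical.
\end{theorem}

Our main result is the converse.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be one of the following:
\begin{enumerate}
\item[(a)] the rainbow closure of any positive braid;
\item[(b)] a maximal $\mathit{tb}$ negative twist knot with odd crossing number $\geq5$;
\item[(c)] a Legendrian knot with a Mondrian front (see Section \ref{sec:mondrian}).
\end{enumerate}
Over any field, an augmentation of $\Lambda$ is fillable if and only if it is non-critical. In that case the filling can be chosen to be decomposable.
\end{theorem}

Every knot with a positive alternating diagram has a maximal $\mathit{tb}$ representative as in (c). The criterion can be made explicit.

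\begin{corollary}\label{cor:main}
Let $\F$ be any field.
\begin{enumerate}
\item Let $\beta$ be a positive braid word of length $\ell$ with non-split closure. An augmentation $\e$ of its rainbow closure is fillable if and only if the crossings of $\beta$ on which $\e$ is non-zero connect all components of the link. In that case, $\e$ is induced by one of the $\ell!$ fillings obtained by pinching the crossings of $\beta$ in some order. In particular, every augmentation of a positive braid knot is fillable.
\item An augmentation of one of the twist knots in {\rm(b)} is fillable if and only if $(a,b)\neq(0,0)$.
\item A knot with a Mondrian front has a non-fillable augmentation to $\F$ if and only if two of its Seifert circles are joined by a non-zero even number of crossings.
\end{enumerate}
\end{corollary}

The closest earlier work on the converse comes from cluster theory. The augmentation varieties in (a) are cluster varieties, and pinching sequences give cluster tori \cite{GSW,CGGS,CGGLSS}. In the sheaf-theoretic setting every cluster torus comes from a filling \cite{CG}. Castronovo, Gorsky, Simental and Speyer \cite{CGSS} conjectured that a point of a locally acyclic cluster variety lies in a cluster torus exactly when its stabilizer in the group of cluster dilations is trivial. They credit the original case, that of open positroid varieties, to Shende and Speyer. They proved the conjecture for a family that includes the simply laced finite types and the top positroid cells of $\mathrm{Gr}(2,n)$ and $\mathrm{Gr}(3,n)$. This yields the sheaf version of the criterion in Corollary \ref{cor:main}(1), over $\C$, for the corresponding links, such as the $(2,n)$ and $(3,n)$ torus links. The conjecture has since been proved for trees by Neville and Simental \cite{NS}, who also disproved it in general, and for locally acyclic surface types by Tyler \cite{Ty}. These works leave open the cases of general positive braids and general positroids. The first is treated in Section \ref{sec:braids}; see Remark \ref{rem:BS}. We also settle the second.

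\begin{theorem}\label{thm:positroid}
A point of a complex open positroid variety lies in a cluster torus if and only if its stabilizer in the group of cluster dilations is trivial.
\end{theorem}

\begin{remark}
The openness in Theorem \ref{thm:obs} has a known counterpart for sheaves \cite{JT,STWZ}, and it is known for the explicit fillings of \cite{GSW,Cas}. Some hypothesis on $\Lambda$ is needed in Theorem \ref{thm:main}; see Remark \ref{rem:41}. We do not answer Question \ref{q:main} for all positive knots, although they all have fillings \cite{HS}. Nor do we show that the tori in Theorem \ref{thm:positroid} are induced by fillings.
\end{remark}

The article is organized as follows. Section \ref{sec:crit} collects properties of augmentation varieties and cobordism maps. Section \ref{sec:open} proves Theorem \ref{thm:obs}. Section \ref{sec:braids} treats positive braids, the main step being Proposition \ref{prop:key}. Section \ref{sec:twist} completes the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}. Section \ref{sec:positroid}, which is independent of the others, proves Theorem \ref{thm:positroid}.

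\section{Critical points of augmentation varieties}\label{sec:crit}

In this section we fix conventions and record how non-critical points behave under DGA homotopy and Legendrian isotopy.

\subsection{Augmentation varieties}
Choose a set $\mathbf t=\{t_1,\dots,t_n\}$ of base points meeting every component of $\Lambda$. The DGA $\A(\Lambda)$ is generated over $\Z$ by the Reeb chords and the $t_a^{\pm1}$. We only use its $\Z/2$-grading, in which positive crossings are even. The differential of a chord involves only shorter chords. An {\bf augmentation} is a unital ring homomorphism to a commutative ring that kills the odd chords and the image of $\partial$. Augmentations form an affine scheme over $\Z$, whose base change to $\K$ is $X(\Lambda)$. All the maps between augmentation varieties below are defined over $\Z$, so they preserve $\F$-points.

Two augmentations are {\bf DGA homotopic} if $\e'-\e=K\circ\partial$ for an odd $(\e,\e')$-derivation $K$. This is an equivalence relation; see \cite[Section 2.2]{GR}. Let $H$ be the affine space of scalar functions on the set of odd chords.

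\begin{lemma}\label{lem:htpy}
There is a morphism $H\times X(\Lambda)\to X(\Lambda)$, $(h,\e)\mapsto h\cdot\e$, such that $H\cdot\e$ is the DGA homotopy class of $\e$, $0\cdot\e=\e$, and each map $\e\mapsto h\cdot\e$ is an automorphism. In particular, invertible functions are constant on DGA homotopy classes.
\end{lemma}

\begin{proof}
Define $\e'=h\cdot\e$ by $\e'(t_a)=\e(t_a)$ and $\e'(q)=\e(q)+K(\partial q)$, where $K$ is the odd $(\e,\e')$-derivation equal to $h$ on odd chords. This is a recursion in order of length. By induction, $\e'-\e=K\partial$ on the subalgebra generated by the chords shorter than $q$, so $\e'(\partial q)=\e(\partial q)+K\partial^2q=0$. The same recursion can be solved for $\e$ in terms of $\e'$. Finally, an invertible function on $H$ is constant.
\end{proof}

The differential of $h\mapsto h\cdot\e$ at $0$ has image
\[
N_\e=\{K\circ\partial\mid K\text{ an odd $(\e,\e)$-derivation}\}\subset T_\e X(\Lambda).
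\]

\subsection{Non-critical points}
The definition of a non-critical point makes sense on any scheme $X$ of finite type over $\K$. By Lemma \ref{lem:htpy}, on $X(\Lambda)$ it depends only on the DGA homotopy class.

\begin{lemma}\label{lem:crit}
\begin{enumerate}
\item Let $Y$ be the product of an algebraic torus and an affine space. If $\Psi:Y\to X$ has surjective differential at $y$, then $\Psi(y)$ is non-critical and is an interior point of $\Psi(Y)$.
\item If $X$ is smooth and irreducible, then $(p,s)\in X\times\G$ is non-critical if and only if $p$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near $p=\Psi(y)$, embed $X$ as a closed subscheme of a smooth variety $Z$ with $T_pZ=T_pX$. Then $Y\to Z$ is smooth at $y$, hence flat and open there. The ideal of $X$ pulls back to zero, so $X=Z$ near $p$. Invertible functions on $Y$ are scalar multiples of characters of the torus, so a logarithmic form on $X$ pulls back to a translation invariant form. If it vanishes at $p$, its pullback is therefore zero. Since $\Psi$ is smooth at $y$, the form vanishes near $p$.

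(2) The logarithmic forms on $X\times\G$ are the forms $\omega+c\,d\log s$ with $\omega$ logarithmic on $X$ and $c\in\K$.
\end{proof}

\subsection{Augmentations induced by cobordisms}\label{sec:cob}
The rank $1$ local systems on a filling $L$ that are trivialized along $\Lambda\setminus\mathbf t$ form the torus $T_L=H^1(L,\Lambda\setminus\mathbf t;\G)$. The induced augmentations are the values of a morphism $f_L^*:T_L\to X(\Lambda)$. Up to sign, the value on $t_a$ is the transition function across that base point. A change of spin structure can be absorbed in the local system. We use the following standard facts; see \cite{EHK} and, for integer coefficients, \cite{ENS,K,CN}.

\medskip
\noindent{\bf (F1)} Up to DGA homotopy, the maps induced by exact cobordisms are invariant under exact isotopy and compatible with concatenation. Thus a Legendrian isotopy from $\Lambda$ to $\Lambda'$ gives morphisms $\psi:X(\Lambda)\to X(\Lambda')$ and $\phi:X(\Lambda')\to X(\Lambda)$ that preserve fillability and are mutually inverse on DGA homotopy classes. By stable tame invariance, the two varieties become isomorphic after multiplying by affine spaces.

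\medskip
\noindent{\bf (F2)} Moving a base point changes $X(\Lambda)$ by an isomorphism, and adding one multiplies it by $\G$. Neither affects fillability.

\medskip
\noindent{\bf (F3)} Resolving an even contractible chord $c$ of $\Lambda_+$ gives a link $\Lambda_-$ and an oriented saddle cobordism. We take $c$ to be proper in the sense of \cite[Definition 4.3]{CN}; this can be arranged by a Legendrian isotopy near $c$. The link $\Lambda_-$ acquires two base points labeled $s$ and $-s^{-1}$. The cobordism map fixes the $t_a$, sends $c$ to $\pm s$, and sends any other chord $q$ to $q$, up to invertible factors, plus words in shorter chords. See \cite[Section 6.5]{EHK} and \cite[Section 4.2]{CN}. (The latter assumes Maslov number $0$, but this triangular form only involves the parity of the grading.)

\medskip
By triangularity, the map in (F3) becomes an isomorphism once $c$ is inverted. Suppose that the old base points meet every component of $\Lambda_-$. Sliding the new base points into the old ones gives
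\begin{equation}\label{eq:pinch}
\{\e\in X(\Lambda_+)\mid\e(c)\neq0\}\;\cong\;X(\Lambda_-)\times\G .
\end{equation}
Here $c$ corresponds to $\pm s$, and each $t_a$ corresponds to $\pm t_a$ times a power of $s$. If $\e$ corresponds to $(\e',s)$ and $\e'$ is induced by a filling of $\Lambda_-$, then $\e$ is induced by the concatenation of that filling with the saddle.

\begin{lemma}\label{lem:isotopy}
In {\rm(F1)}, suppose $X(\Lambda)$ is smooth and irreducible. Then so is $X(\Lambda')$, and $\e$ is non-critical if and only if $\psi(\e)$ is.
\end{lemma}

\begin{proof}
The first claim follows from stable tame invariance. Let $\e$ be non-critical, and let $\omega$ be a logarithmic form vanishing at $\psi(\e)$. Then $\psi^*\omega$ vanishes at $\e$, so it is zero. By Lemma \ref{lem:htpy}, $\psi\circ\phi$ fixes every invertible function, so $\omega=\phi^*\psi^*\omega=0$. Conversely, if $\psi(\e)$ is non-critical, the same argument applies to $\phi(\psi(\e))$, which is DGA homotopic to $\e$.
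\end{proof}

\section{Open sets from Lagrangian fillings}\label{sec:open}

In this section $\Lambda$ is a knot with one base point, so $T_L=H^1(L;\G)$. The filling $L$ is connected, since $\R^4$ contains no closed exact Lagrangian. We use the isomorphism of Gao and Rutherford \cite[Proposition 3.4 and Remark 3.5]{GR}: if $\rho_1,\rho_2$ are local systems of finite rank on $L$, inducing representations $\phi_1,\phi_2$ of $\A(\Lambda)$, then
\begin{equation}\label{eq:seidel}
H^*\Hom_+(\phi_1,\phi_2)\cong H^*(L;\rho_1^\vee\otimes\rho_2)
\end{equation}
as $\Z/2$-graded spaces. Here $\Hom_+(\phi_1,\phi_2)$ is the $(1,2)$ summand of the linearization of the DGA of the $2$-copy of $\Lambda$, taken with respect to $\phi_1$ on the first copy and $\phi_2$ on the second. They apply the rank $1$ case to prove that $f_L^*$ is injective. A rank $2$ local system gives the infinitesimal statement.

\begin{proposition}\label{prop:tangent}
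Let $\rho\in T_L$ and $\e=f_L^*(\rho)$. The differential of $f_L^*$ induces an isomorphism $H^1(L;\K)\to T_\e X(\Lambda)/N_\e$.
\end{proposition}

\begin{proof}
By the formula for the $2$-copy differential \cite[Proposition 4.14]{NRSSZ}, $\Hom_+(\e,\e)$ is the direct sum of an even line with zero differential and the complex of $(\e,\e)$-derivations of $\A(\Lambda)$ with its parity reversed. Hence
\begin{equation}\label{eq:odd}
T_\e X(\Lambda)/N_\e\cong H^{\mathit{odd}}\Hom_+(\e,\e).
\end{equation}
By (\ref{eq:seidel}), this space has dimension $b_1(L)$. It remains to prove injectivity.

Suppose $0\neq\xi\in H^1(L;\K)$ maps to $K\circ\partial\in N_\e$. Let $S=\K[\delta]/(\delta^2)$. The homomorphism $\rho_\xi=\rho\cdot(1+\delta\xi):\pi_1(L)\to S^*$ is a rank $2$ local system over $\K$, and it induces $\phi=\e+\delta K\partial$. The invariants of $\rho^\vee\otimes\rho_\xi$ form the line $\delta\K\subset S$. So by (\ref{eq:seidel}), $H^{\mathit{even}}\Hom_+(\e,\phi)$ has dimension $1$.

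On the other hand, let $\widetilde K$ be the odd derivation of the $2$-copy DGA that sends each chord $q$ of the second copy to the scalar $K(q)$ and all other generators to $0$. Then
\[
\theta=\mathrm{id}+\delta(\partial\widetilde K+\widetilde K\partial)
\]
is a DGA automorphism over $S$. It respects the link grading and satisfies $(\e,\e)\circ\theta=(\e,\phi)$. Its linearization is an isomorphism $\Hom_+(\e,\phi)\cong\Hom_+(\e,\e)\otimes S$. By (\ref{eq:seidel}), the even cohomology of the right side has dimension $2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
The set in question is the image $U$ of the morphism $T_L\times H\to X(\Lambda)$, $(\rho,h)\mapsto h\cdot f_L^*(\rho)$. By Proposition \ref{prop:tangent}, the differential is surjective at each point $(\rho,0)$. By Lemma \ref{lem:crit}(1), each $f_L^*(\rho)$ is non-critical and interior to $U$. The automorphisms of Lemma \ref{lem:htpy} preserve $U$ and carry these points to all other points of $U$.
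\end{proof}

\begin{remark}\label{rem:41}
The maximal $\mathit{tb}$ figure-eight knot has $\mathit{tb}=-3$, so it has no orientable filling. It has an augmentation $\e$ whose linearized homology lies in odd degrees; see \cite{EN}. By \cite[Corollary 5.6]{NRSSZ} and (\ref{eq:odd}), $T_\e X(\Lambda)=N_\e$, so $\e$ is non-critical by Lemma \ref{lem:crit}(1). Thus the converse of Theorem \ref{thm:obs} fails for general knots.
\end{remark}

\section{Fillings of positive braid closures}\label{sec:braids}

This section proves Theorem \ref{thm:main}(a). Any crossing on which $\e$ is non-zero can be pinched. The difficulty is to find one for which the resulting augmentation is again non-critical.

\subsection{The augmentation variety}
Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$ be a positive word on $n$ strands, read from left to right, with positions numbered from top to bottom. Write $z_j$ for the $j$-th crossing and for the corresponding coordinate. Let $B_j$ be the identity matrix with the block $\left(\begin{smallmatrix}z_j&1\\1&0\end{smallmatrix}\right)$ in rows and columns $i_j,i_j+1$. Put $M_j=B_1\cdots B_j$ and $M=M_\ell$.

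We present the rainbow closure $\Lambda_\beta$ as the $(-1)$-closure of $\beta\Delta^2$, where $\Delta$ is the half twist, with one base point on each strand. Then every crossing of $\beta$ is a proper contractible chord \cite[Proposition 4.5]{CN}, and resolving it deletes that letter from $\beta$. By \cite[Section 5.1]{CN}, the even chords are the crossings of $\beta\Delta^2$ and are cycles. The differentials of the odd chords are the entries of $1+MM'\,\mathrm{diag}(t_a)$, where $M'$ is the analogous matrix of $\Delta^2$. In particular, DGA homotopic augmentations are equal. The crossings of $\Delta^2$ are free coordinates on the products $M'$ of an upper and a lower unitriangular matrix. Therefore
\[
X_\beta:=X(\Lambda_\beta)=\{p\in\K^\ell\mid M(p)=U_-DU_+\text{ for some }U_-,D,U_+\},
\]
where $U_-$ and $U_+$ are lower and upper unitriangular and $D$ is invertible and diagonal. This is a non-empty open subset of $\K^\ell$, and $t_a=-D_{aa}^{-1}$.

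For $p\in X_\beta$, let $W_p\subset T_p^*X_\beta$ be the span of the $dt_a$. Let $G_p$ be the graph whose vertices are the $n$ strands of $\beta$ and whose edges are the crossings with $z_j(p)\neq0$. The generators missing from $\beta$ divide it into $b(\beta)$ {\bf blocks}, and $X_\beta$ is the product of the varieties of the blocks. Call $p$ {\bf connected} if $G_p$ has exactly $b(\beta)$ components.

\begin{proposition}\label{prop:braid}
For $p\in X_\beta(\F)$ the following are equivalent.
\begin{enumerate}
\item $p$ is fillable.
\item $p$ is non-critical.
\item $p$ is connected.
\item $p$ is induced by a filling obtained by pinching all crossings of $\beta$ in some order and capping the resulting unlink with disks.
\end{enumerate}
\end{proposition}

The proof is given at the end of the section.

\subsection{Logarithmic forms}
Fix $p\in X_\beta$. For a diagonal matrix $\lambda$, put
\[
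\omega_\lambda=\sum_a\lambda_a\,d\log D_{aa},\qquad A_j=M_j^{-1}U_-\lambda U_-^{-1}M_j\quad(0\leq j\leq\ell).
\]
Then $A_0$ is lower triangular and $A_\ell=U_+^{-1}\lambda U_+$ is upper triangular, and both have diagonal $\lambda$. In rows and columns $i_j,i_j+1$, the blocks of $A_{j-1}$ and $A_j=B_j^{-1}A_{j-1}B_j$ are respectively
\begin{equation}\label{eq:block}
\begin{pmatrix}\mu&\eta\\ \gamma_j&\nu\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}\nu+\gamma_jz_j&\gamma_j\\ \eta+z_j(\mu-\nu-\gamma_jz_j)&\mu-\gamma_jz_j\end{pmatrix}.
\end{equation}
The diagonal part of $U_-^{-1}(dM\,M^{-1})U_-$ is $d\log D$, and $dB_j\,B_j^{-1}=E_{i_j,i_j+1}\,dz_j$, where $E_{rs}$ denotes a matrix unit. Hence
\begin{equation}\label{eq:omega}
\omega_\lambda(p)=\mathrm{tr}(A_0\,dM\,M^{-1})=\sum_j\gamma_j\,dz_j .
\end{equation}
Conjugation by $B_j$ preserves triangularity outside the $2\times2$ block. So (\ref{eq:block}) gives the following rule.

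\medskip
\noindent{\bf (R)} Suppose $\gamma_j=0$. If $A_{j-1}$ is lower triangular, so is $A_j$. If $A_j$ is upper triangular, so is $A_{j-1}$. The diagonal of $A_j$ is that of $A_{j-1}$ with entries $i_j$ and $i_j+1$ exchanged.

\begin{lemma}\label{lem:rank}
View $\lambda$ as a function on strands, numbered by their left endpoints. Then $\omega_\lambda(p)=0$ if and only if $\lambda$ is locally constant on $G_p$. Thus $\dim W_p\leq n-b(\beta)$, with equality exactly when $p$ is connected. Moreover, strands in the same component of $\Lambda_\beta$ lie in the same component of $G_p$.
\end{lemma}

\begin{proof}
If all $\gamma_j$ vanish, then by (R) every $A_j$ is diagonal, with its entries carried along the strands. By (\ref{eq:block}), $z_j(\mu-\nu)=0$ at each crossing. So $\lambda$ is locally constant on $G_p$.

Conversely, let $\lambda$ be locally constant. By (\ref{eq:block}), each $\lambda_{(j)}=M_j^{-1}\lambda M_j$ is diagonal, with its entries carried along the strands. The matrix $U_-^{-1}\lambda U_-=DU_+\lambda_{(\ell)}U_+^{-1}D^{-1}$ is both lower and upper triangular, so it equals both $\lambda$ and $\lambda_{(\ell)}$. Hence $A_j=\lambda_{(j)}$ and all $\gamma_j$ vanish. The equality $\lambda_{(\ell)}=\lambda$ says that $\lambda$ is constant on link components, which gives the last claim.
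\end{proof}

\subsection{Choosing a crossing to pinch}

\begin{proposition}\label{prop:key}
Suppose that $G_p$ is connected and $\ell\geq n$. Then there is a crossing $k$ with $z_k(p)\neq0$ and $dz_k\notin W_p$.
\end{proposition}

\begin{proof}
Let $\tau=\{k\mid z_k(p)\neq0\}$, and suppose that $dz_k\in W_p$ for all $k\in\tau$. We will show that $\ell=n-1$. Since $\dim W_p=n-1$, we have $|\tau|\leq n-1$. So $G_p$ is a tree and $|\tau|=n-1$. For $k\in\tau$, choose $\lambda^k$ with $\omega_{\lambda^k}(p)=dz_k$, and write $A^k_j$ for the associated matrices. For fixed $j$, the matrices $A_j^k$ commute with one another.

\medskip
\noindent{\bf Step 1.} {\it The shape of the matrices.}

By (\ref{eq:omega}) and (R), $A_j^k$ is lower triangular for $j<k$ and upper triangular for $j\geq k$. Since $A^k_{k-1}$ and $A^k_k$ are conjugate by $B_k$, both are diagonal outside the block at $k$. In (\ref{eq:block}) we have $\gamma_k=1$ and $\eta=0$, and the lower left entry of the second block is $0$. So $\mu-\nu=z_k$, and
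\begin{equation}\label{eq:shape}
A^k_{k-1}=C+E_{i_k+1,i_k},\qquad A^k_k=C+E_{i_k,i_k+1}
\end{equation}
for one and the same diagonal matrix $C$.

Let $j\in\tau$ with $j\neq k$. The matrix $A^k_{j-1}$ commutes with the block diagonal matrix $A^j_{j-1}$, so their blocks at $j$ commute. The block of $A^j_{j-1}$ has lower left entry $1$, so its centralizer is spanned by itself and the identity. The block of $A^k_{j-1}$ has lower left entry $0$. It is therefore scalar.

Smooth all the crossings in $\tau$, and call the strands of the resulting braid {\bf threads}. We have shown that the diagonal entries of the $A^k_j$ are constant along threads. They equal $\lambda^k$ at both ends. The $\lambda^k$ and the identity span all diagonal matrices, so each thread ends in the position where it begins. Number the threads by this position. For $k\in\tau$, let $u(k)$ and $v(k)$ be the upper and lower threads at $k$.

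\medskip
\noindent{\bf Step 2.} {\it Two paths that cannot cross.}

For $k\in\tau$, define two paths in the braid diagram that start at $k$, move to the right, and go straight through all crossings not in $\tau$. The {\bf sinking path} starts on $u(k)$ and leaves every later crossing of $\tau$ that it meets in the lower position. The {\bf rising path} starts on $v(k)$ and leaves every such crossing in the upper position. We claim that the sinking path is always strictly above the rising path.

Let $R_j$ be the off-diagonal part of $A_j^k$. At each $j\neq k$, either $z_j=0$ or the block of $A^k_{j-1}$ is scalar. So conjugation by $B_j$ takes the diagonal part of $A^k_{j-1}$ to that of $A^k_j$, and $R_j=B_j^{-1}R_{j-1}B_j$. With $i=i_k$, (\ref{eq:shape}) gives for $j\geq k$
\[
R_j=P^{-1}E_{i,i+1}P,\qquad P=B_{k+1}\cdots B_j .
\]
This matrix is strictly upper triangular. Hence
\begin{equation}\label{eq:rs}
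(P^{-1})_{r,i}\neq0\ \text{ and }\ P_{i+1,s}\neq0\quad\Longrightarrow\quad r<s .
\end{equation}

The entry $P_{i+1,s}$ is a sum over paths from position $i+1$ to position $s$. At a crossing $m$, such a path either goes straight through with weight $1$, or stays in the upper position with weight $z_m$. The inverse of the block of $B_m$ is $\left(\begin{smallmatrix}0&1\\1&-z_m\end{smallmatrix}\right)$. So $(P^{-1})_{r,i}$ is a similar sum over paths from position $i$ to position $r$, which may instead stay in the lower position with weight $-z_m$. A path of non-zero weight changes strands only along edges of $G_p$, using each at most once. As $G_p$ is a tree, the path is determined by its endpoints, so there is no cancellation in these sums. The rising path contributes to the first sum and the sinking path to the second. Thus (\ref{eq:rs}) proves the claim.

The same claim holds for the sinking and rising paths that move to the left from $k$. Indeed, the $B_j$ are symmetric, so transposing the strictly lower triangular matrices $R_j$, $j<k$, gives the same situation for the reversed word.

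\medskip
\noindent{\bf Step 3.} {\it The threads do not cross.}

A sinking path changes threads only by passing from $u(j)$ to $v(j)$ at some $j\in\tau$, and it does so whenever it can. Likewise, a rising path passes from $v(j)$ to $u(j)$.

First, $u(k)<v(k)$ for all $k\in\tau$. Assume this for all later elements of $\tau$. Moving to the right from $k$, the sinking path then ends in a position $\geq u(k)$, and the rising path ends in a position $\leq v(k)$. Step 2 gives $u(k)<v(k)$.

Next, $u$ is injective. Otherwise choose $k<k'$ in $\tau$ with $u(k)=u(k')$ and with no such element between them. The sinking path moving right from $k$ passes to $v(k')$ and ends in a position $\geq v(k')$. The rising path ends in a position $\leq v(k)$. So $v(k')<v(k)$. The paths moving left from $k'$ give $v(k)<v(k')$, a contradiction. In the same way, $v(k)=v(k')$ would give both $u(k)<u(k')$ and $u(k')<u(k)$, so $v$ is injective.

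Since $|\tau|=n-1$, it follows that $u(\tau)=\{1,\dots,n-1\}$ and $v(\tau)=\{2,\dots,n\}$. Then $\sum_k(v(k)-u(k))=n-1$, so $v(k)=u(k)+1$ for all $k$. By injectivity, the sinking and rising paths from $k$ never change threads, in either direction. By Step 2, thread $a$ lies above thread $a+1$ everywhere, for every $a$. So the threads have no crossings, and $\ell=|\tau|=n-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:braid}]
(3)$\Rightarrow$(4). We use induction on $\ell$. If $\ell=0$, then $X_\beta$ is a single point, which the disks must induce. Let $\ell>0$. For a crossing $k$ with $z_k(p)\neq0$, let $\beta'$ be $\beta$ with that letter deleted, and let $p$ correspond to $(p',s)\in X_{\beta'}\times\G$ under (\ref{eq:pinch}). It suffices to choose $k$ so that $p'$ is connected.

Suppose some generator is repeated in $\beta$. Applying Proposition \ref{prop:key} to its block gives $k$ with $z_k(p)\neq0$ and $dz_k\notin W_p$. The isomorphism (\ref{eq:pinch}) identifies $W_p\oplus\K\,dz_k$ with $W_{p'}\oplus\K\,ds$. So
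\[
\dim W_{p'}=n-b(\beta)\geq n-b(\beta'),
\]
and $p'$ is connected by Lemma \ref{lem:rank}.

Suppose no generator is repeated. Then $G_p$ needs all $\ell$ crossings as edges, so any $k$ may be used. Each block of $\beta'$ closes to a knot, so $p'$ is connected by Lemma \ref{lem:rank}.

(4)$\Rightarrow$(2). By (\ref{eq:pinch}), the augmentations induced by such a filling form an open torus. Apply Lemma \ref{lem:crit}(1).

(2)$\Rightarrow$(3). If $\lambda$ is locally constant on $G_p$, then $\omega_\lambda$ vanishes at $p$, hence everywhere. Evaluating at a point with all $z_j\neq0$ shows that $\lambda$ is constant on blocks.

(4)$\Rightarrow$(1) is clear.

(1)$\Rightarrow$(3). Let $p$ be induced by $L$. In logarithmic coordinates, the differential of $(t_1,\dots,t_n)\circ f_L^*$ is the first map in the exact sequence
\[
H^1(L,\Lambda_\beta\setminus\mathbf t;\K)\to H^1(\Lambda_\beta,\Lambda_\beta\setminus\mathbf t;\K)\to H^2(L,\Lambda_\beta;\K).
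\]
So $\dim W_p\geq n-b_0(L)$. The boundaries of distinct components of $L$ have linking number $0$, and all crossings of $\beta$ are positive. Hence each component of $L$ bounds a non-empty union of blocks, and $b_0(L)\leq b(\beta)$. Now apply Lemma \ref{lem:rank}.
\end{proof}

Corollary \ref{cor:main}(1) follows, using the last statement of Lemma \ref{lem:rank}.

\begin{remark}\label{rem:BS}
The induction for (3)$\Rightarrow$(4) applies equally to the algebraic opening of crossings in \cite{CGGS}, whose tori are cluster tori \cite{CGGLSS}. On $X_\beta$ the cluster dilations act through the diagonal torus \cite{CGSS}, and a point with trivial stabilizer is connected. So the argument also proves the conjecture of \cite{CGSS} for double Bott--Samelson varieties of type $A$.
\end{remark}

\section{Twist knots and alternating knots}\label{sec:twist}

In this section we extend Proposition \ref{prop:braid} to Legendrians that reduce to a positive braid closure without losing any augmentations.

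\subsection{Forced pinch moves}
Consider two vertically adjacent, oppositely oriented strands of a front. A {\bf pinch move} replaces them with a right cusp followed by a left cusp. After the two strands are brought close together, this is the resolution of the short chord $c$ between them, as in (F3). Call the move {\bf forced} if every $2$-graded normal ruling of the front pairs the two strands at that place.

\begin{lemma}\label{lem:forced}
For a forced pinch move, $\e(c)\neq0$ for every augmentation $\e$ of $\Lambda_+$ to $\K$.
\end{lemma}

\begin{proof}
Shrink $c$ through length zero to obtain a Legendrian $\Lambda_\times$. Its Lagrangian diagram is that of $\Lambda_+$ with the crossing $c$ changed to a very short odd chord $\hat c$, and $\partial\hat c=0$. The two diagrams have the same disks without corners at this crossing. So an augmentation with $\e(c)=0$ gives an augmentation of $\Lambda_\times$. By \cite{HR}, the existence of a $2$-graded augmentation to a field implies that $\Lambda_\times$ has a $2$-graded normal ruling.

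In the front of $\Lambda_\times$, the two strands have been pushed through each other, creating two odd crossings. The ruling cannot switch at them, so it does not pair the two strands. Removing these crossings gives a $2$-graded normal ruling of $\Lambda_+$ that does not pair the strands either, a contradiction.
\end{proof}

\begin{proposition}\label{prop:reduce}
Suppose that Legendrian isotopies and forced pinch moves take $\Lambda$ to a rainbow closure $\Lambda_\beta$. Then every non-critical augmentation of $\Lambda$ to $\F$ is induced, up to DGA homotopy, by a decomposable filling. Moreover, all augmentations of $\Lambda$ to $\F$ are non-critical if and only if the same holds for $\Lambda_\beta$.
\end{proposition}

\begin{proof}
We prove these statements, together with smoothness and irreducibility of $X(\Lambda)$, by induction on the number of moves. For $\Lambda_\beta$ they follow from Proposition \ref{prop:braid}. They are preserved by isotopy, by (F1) and Lemma \ref{lem:isotopy}. They are preserved by changes of base points, by (F2) and Lemma \ref{lem:crit}(2). For a forced pinch move, first add enough base points. Then Lemma \ref{lem:forced} and (\ref{eq:pinch}) give $X(\Lambda_+)\cong X(\Lambda_-)\times\G$, and Lemma \ref{lem:crit}(2) applies again.
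\end{proof}

\subsection{Mondrian fronts}\label{sec:mondrian}
We call an oriented front a {\bf Mondrian front} if:
\begin{itemize}
\item all of its crossings are positive;
\item its Seifert circles, obtained by smoothing all crossings horizontally, have two cusps each and bound pairwise disjoint disks, called {\bf eyes};
\item the crossings between any two eyes form a single {\bf bundle}, meaning that they are consecutive and separated by empty bigons.
\end{itemize}

The name and the construction come from Ng \cite{Ng}, who realizes every reduced alternating diagram by a front whose regions of one checkerboard color are eyes. If the diagram is also positive, its Seifert circles bound these regions. Flypes make the crossings between any two of them consecutive. So every knot with a positive alternating diagram has a Mondrian front. Such a front has maximal $\mathit{tb}$ by \cite{Ng}.

After a planar isotopy, we may assume that distinct bundles lie over disjoint intervals of the $x$-axis.

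\begin{lemma}\label{lem:mondrian}
Forced pinch moves and a Legendrian isotopy take a Mondrian front, whose bundles have $m_1,\dots,m_r$ crossings, to the rainbow closure of $\sigma_1^{m_1}\sigma_3^{m_2}\cdots\sigma_{2r-1}^{m_r}$, possibly with extra trivial strands.
\end{lemma}

\begin{proof}
Given a normal ruling, let $\Gamma$ be the plane multigraph whose vertices are the eyes and whose edges are the crossings that are not switches. Smoothing the switches gives a link diagram with checkerboard graph $\Gamma$. By the definition of a ruling, this link has one component for each left cusp, hence one for each vertex of $\Gamma$. The number of components of any link diagram equals the nullity of the mod $2$ Laplacian matrix of its checkerboard graph \cite{SW}. So this matrix is zero, and each bundle contains an even number of non-switches. Thus each ruling path leaves a bundle on the eye along which it entered. It follows that, away from the bundles, the ruling pairs the two strands of each eye.

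Pinching an eye between two of its bundles is therefore forced, and the result is again a Mondrian front. Repeat until no eye meets two bundles. What remains is a split union of standard unknots and standard $(2,m_i)$ torus links, which is Legendrian isotopic to the stated closure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Positive braids were treated in Section \ref{sec:braids}. For a knot with a Mondrian front, fillable augmentations are non-critical by Theorem \ref{thm:obs}. The converse follows from Lemma \ref{lem:mondrian} and Proposition \ref{prop:reduce}. This proves (c).

If $m$ is odd, every point of $X_{\sigma_1^m}$ is connected, by Lemma \ref{lem:rank}. If $m>0$ is even, the origin lies in $X_{\sigma_1^m}$ and is not connected. Each of these varieties has points over every field, because it contains the torus of a pinching sequence. So the last statement of Proposition \ref{prop:reduce} gives Corollary \ref{cor:main}(3).

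By the classification in \cite{ENV}, a twist knot as in (b) is Legendrian isotopic to one of the fronts $K_{z_+,z_-}$ of \cite[Section 4.3]{GR}. These are Mondrian fronts. Their eyes form an even cycle, in which one bundle consists of the crossings $a,b$ and every other bundle is a single crossing. This proves (b). By \cite[Sections 4.1 and 4.3]{GR}, the augmentation variety is $\{1+ab\neq0\}\subset\K^2$. Since $1+ab$ is irreducible, the logarithmic forms are the multiples of $(b\,da+a\,db)/(1+ab)$. This form vanishes only at the origin, which proves Corollary \ref{cor:main}(2).
\end{proof}

\section{Cluster tori in positroid varieties}\label{sec:positroid}

In this section we work over $\C$ and prove Theorem \ref{thm:positroid}.

\subsection{Stabilizers}
Let $A$ be the cluster algebra of an ice quiver with extended exchange matrix $(b_{ij})$ and invertible frozen variables. The group $\Dil(A)$ of {\bf cluster dilations} consists of the rescalings $x_i\mapsto h_ix_i$ of a seed with $\prod_ih_i^{b_{ij}}=1$ for every mutable $j$. It acts freely on each cluster torus, which is one direction of the theorem.

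All our cluster algebras are locally acyclic and of really full rank, meaning that the rows of $(b_{ij})$ span the integer lattice. We use two results of Muller \cite{Mu,Mu2}. First, if freezing a variable $x$ gives a locally acyclic cluster algebra, then that algebra is $A[x^{-1}]$. Second, $\mathrm{Spec}\,A$ is covered by such localizations in which there are no arrows between mutable vertices.

\begin{lemma}\label{lem:stab}
A point $p\in\mathrm{Spec}\,A$ has finite stabilizer if and only if the differentials of the frozen variables are linearly independent at $p$.
\end{lemma}

\begin{proof}
Choose a localization as above containing $p$, with mutable set $I$. After mutating and freezing further, we may assume that $x_i(p)=x_i'(p)=0$ for $i\in I$, and that $x_j(p)\neq0$ for $j\notin I$. The stabilizer consists of the $h\in\Dil(A)$ with $h_j=1$ for $j\notin I$. So it is finite exactly when the rows indexed by $I$ are linearly independent.

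The localization is presented by the exchange relations for $i\in I$. So $T_p^*$ is spanned by the $dx_i$, $dx_i'$ and $d\log x_j$, subject only to $\sum_jb_{ji}\,d\log x_j=0$ for $i\in I$. By full rank, the frozen differentials are dependent exactly when a non-trivial combination of the columns indexed by $I$ vanishes in all rows that are mutable for $A$. The two conditions agree by skew-symmetry.
\end{proof}

Say that a quiver $Q$ has property $(*)$ if, for every ice quiver of really full rank with mutable part $Q$, each point with finite stabilizer lies in a cluster torus. This is invariant under mutation, and it suffices to check it for one such ice quiver. Indeed, any two are related by adding or deleting zero frozen rows and by adding integer combinations of other rows to a frozen row. The first operation changes the variety and the dilation group by a torus factor. The second is a monomial change of variables that preserves cluster tori and dilations; see \cite[Section 5]{LS} and \cite{CGSS}.

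\subsection{Double bridges}
The affine cone over an open positroid variety is the cluster variety of a reduced plabic graph, with faces labeled by Pl\"ucker coordinates \cite{GL}. It is locally acyclic \cite{MS} and of really full rank; see \cite{CGSS}. We label faces by the targets of strands; the other convention is the mirror image. Call the mutable quiver of such a graph a {\bf positroid quiver}.

We use the reduction of Muller and Speyer \cite[Section 4]{MS}; see also \cite{GL2}. Every non-empty positroid quiver is mutation equivalent to the quiver $Q$ of a reduced plabic graph that has two consecutive bridges of opposite colors attached at adjacent boundary vertices $i,i+1$. Let $x$ be the square face between the bridges, and $y$ the face across the inner bridge. The other three faces adjacent to $x$ are boundary faces, so the exchange relation at $x$ is
\begin{equation}\label{eq:exchange}
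xx'=m_1y+m_2
\end{equation}
with $m_1,m_2$ frozen monomials. Removing one or both bridges shows that $Q-x$ and $Q-x-y$ are positroid quivers.

\begin{lemma}\label{lem:dy}
On this positroid variety, $dy\neq0$ at every point where $y=0$.
\end{lemma}

\begin{proof}
The relation (\ref{eq:exchange}) is a three term Pl\"ucker relation. Two of the four strands around the square end at $i$ and $i+1$. For suitable $S$, $j$ and $j'$ we have
\[
\{x,x'\}=\{\Delta_{S\cup\{i,j\}},\ \Delta_{S\cup\{i+1,j'\}}\},\qquad y=\Delta_{S\cup\{i,j'\}} .
\]
The two bridges act by the two opposite elementary operations on columns $i$ and $i+1$. Together with column scalings, they sweep out a dense subset of $GL_2$. So the closure of the positroid variety is invariant under this $GL_2$. The operation of adding a multiple of column $i+1$ to column $i$ therefore gives a vector field on the variety. The derivative of $y$ along it is $\pm\Delta_{S\cup\{i+1,j'\}}$. By (\ref{eq:exchange}), this is non-zero where $y=0$.
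\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positroid}]
We show by induction on the number of vertices that positroid quivers have property $(*)$. This is clear for the empty quiver. Otherwise take $Q,x,y$ as above, with $A$ the coordinate ring of the cone, and let $p$ have finite stabilizer. Freezing $x$, or mutating at $x$ and freezing $x'$, gives the mutable quiver $Q-x$. So we are done if $p$ has finite stabilizer as a point of $\mathrm{Spec}\,A[x^{-1}]$ or of $\mathrm{Spec}\,A[x'^{-1}]$. By (\ref{eq:exchange}), a dilation $h$ of either localization that fixes the frozen variables lies in $\Dil(A)$ exactly when $h_y=1$.

\medskip
\noindent{\bf Case 1.} $y(p)\neq0$, and $x(p)\neq0$ or $x'(p)\neq0$.

A dilation of the corresponding localization that fixes $p$ must fix $y$ and the frozen variables. So it lies in $\Dil(A)$, and the stabilizer is still finite.

\medskip
\noindent{\bf Case 2.} $y(p)=0$.

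Then $x(p)x'(p)\neq0$. Suppose both new stabilizers are infinite. Let $W\subset T_p^*$ be the span of the differentials of the frozen variables of $A$. By Lemma \ref{lem:stab}, $dx$ and $dx'$ lie in $W$, so $dy\in W$ by (\ref{eq:exchange}). Choose a dilation $h$ of $A[x^{-1}]$ that fixes $p$ and does not lie in $\Dil(A)$. It acts trivially on $W$ and multiplies $dy$ by $h_y\neq1$. So $dy=0$, contradicting Lemma \ref{lem:dy}.

\medskip
\noindent{\bf Case 3.} $x(p)=x'(p)=0$.

Then $y(p)\neq0$. The vertex $y$ is mutable, since otherwise rescaling $x$ alone would give an infinite stabilizer. Let $A''$ be the cluster algebra obtained by deleting $x$ and freezing $y$. It has really full rank and mutable quiver $Q-x-y$, and $A[y^{-1}]$ is generated by $A''$, $x$ and $x'$. Let $p''$ be the restriction of $p$ to $A''$.

A dilation of $A''$ that fixes $p''$ fixes $y$ and the frozen variables. Since $b_{xy}=\pm1$, we can extend it to an element of $\Dil(A)$ by solving the equation at $y$ for $h_x$. The extension fixes $p$. So $p''$ has finite stabilizer. By induction, mutations away from $x$ and $y$ lead to a seed in which $x$ is the only variable that vanishes at $p$.

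In this seed, $x$ and $y$ are still joined by one arrow. As in \cite[Section 3]{NS}, we finish by mutating at these two vertices. This gives five cluster variables $w_r$, $r\in\Z/5$, and each pair $w_r,w_{r+1}$ forms a cluster with the remaining variables. They satisfy $w_{r-1}w_{r+1}=n_rw_r+n_r'$, where $n_r,n_r'$ are monomials that do not vanish at $p$. So no two consecutive $w_r$ vanish at $p$. As $5$ is odd, some two consecutive $w_r$ are both non-zero, and $p$ lies in their cluster torus.
\end{proof}

Up to torus factors, open positroid varieties are the augmentation varieties of Legendrian positroid links \cite{CGGS2}. By Lemma \ref{lem:stab} and property $(*)$, every non-critical complex augmentation of such a link lies in a cluster torus. The geometric step remains.

\begin{question}
Is every non-critical augmentation of a Legendrian positroid link induced by a decomposable filling?
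\end{question}

\end{document}
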